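# Langevin's recombination law as the mean-field limit of annihilating Coulomb particles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider $N$ Brownian point charges in $\mathbb R^d$, $d\ge2$, which interact through the exact Coulomb force and are removed in pairs when they collide. There is no cutoff, no reaction radius and no prescribed reaction rate. We prove that this system is globally well posed and that it converges to the drift–diffusion–Poisson system with Langevin's recombination term. The convergence holds for every coupling strength, on every bounded time interval, with an algebraic rate. It also holds when the noise vanishes like a small power of $N$. In dimension two this solves the mean-field problem posed by van Meurs and Tardy.

## 1. Introduction

### 1.1 Model and results

Let $K(x)=x/(|\mathbb S^{d-1}||x|^d)=-\nabla g(x)$ be the Coulomb force, so that $\nabla\cdot K=\delta_0$. Fix a finite set of species $a$, mobilities $m_a>0$, and a symmetric matrix $(J_{ab})$ with nonzero entries. A pair of species is *attractive* if $J_{ab}<0$. Put
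$$c_{ab}=m_aJ_{ab},\qquad \kappa_{ab}=(m_a+m_b)\max(-J_{ab},0).$$
The main example is that of signed charges: $a\in\{+1,-1\}$ and $J_{ab}=ab$.

Particle $i$ has species $a_i$, and we write $m_i=m_{a_i}$, $c_{ij}=c_{a_ia_j}$, and so on. Given independent Brownian motions $W^i$ and $\nu>0$, the living particles obey
$$dX^i=V^i\,dt+\sqrt{2\nu m_i}\,dW^i,\qquad V^i=\frac1N\sum_{j\ne i,\ j\text{ alive}}c_{ij}K(X^i-X^j).\tag{1}$$
Two particles are removed when they meet. We write $\zeta_i$ for the removal time of particle $i$, and freeze $X^i$ from that time on.

**Theorem 1.** For every $d\ge2$, every $N$, every $\nu>0$ and all distinct initial positions, (1) has a unique global strong solution. Almost surely, the pair forces are locally integrable in time, the positions have left limits at each collision time, and exactly one pair meets at that time. This pair is attractive.

Our main result identifies the limit of the empirical measures
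$$\mu^a_t=\frac1N\sum_{a_i=a}1_{t<\zeta_i}\,\delta_{X^i_t}$$
as the solution of
$$\partial_t\rho^a+\nabla\cdot(\rho^av^a)=\nu m_a\Delta\rho^a-\Lambda^a\rho^a,\qquad v^a=\sum_bc_{ab}K*\rho^b,\quad \Lambda^a=\sum_b\kappa_{ab}\rho^b.\tag{2}$$

Let $\rho^a_0\in C_c^\infty$ be nonnegative and nonzero, with $\sum_a\int\rho_0^a=1$. Then (2) has a global smooth solution (Lemma 3). Assume that the number $N_a$ of particles of species $a$ satisfies $|N_a/N-\int\rho^a_0|\le N^{-1/2}$. Let the $X_0^i$ be independent of each other and of the noise, with densities proportional to $\rho_0^{a_i}$.

Write $\|f\|_*=\sup\{\langle f,\phi\rangle:|\phi|\le1,\ \operatorname{Lip}\phi\le1\}$. Let $\bar X^i$ be the independent diffusions
$$d\bar X^i=v^{a_i}(t,\bar X^i)\,dt+\sqrt{2\nu m_i}\,dW^i,\qquad \bar X^i_0=X^i_0 .$$
Kill them, using independent clocks, at rate $\Lambda^{a_i}(t,\bar X^i_t)$, and call the killing times $\bar\zeta_i$.

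**Theorem 2.** Let $d\ge2$, $\alpha=1/(5(d+2)^2)$ and $T<\infty$. The following hold for all $N$ and all $\nu\in[N^{-\alpha},1]$, with constants independent of $N$ and $\nu$.

(a) *Mean-field limit.*
$$\mathbb E\sup_{t\le T}\sum_a\|\mu_t^a-\rho_t^a\|_*\le CN^{-\alpha}.$$

(b) *Propagation of chaos for paths and lifetimes.* Take any $k$ particles, labelled $1,\dots,k$, and times $t_1,\dots,t_k\le T$. If $F$ is a function of $k$ paths that is bounded by $1$ and $1$-Lipschitz for the uniform norm, then
$$\Big|\mathbb E\big[F((X^i_{\cdot\wedge t_i})_{i\le k});\ \zeta_i>t_i\ \forall i\le k\big]-\mathbb E\big[F((\bar X^i_{\cdot\wedge t_i})_{i\le k});\ \bar\zeta_i>t_i\ \forall i\le k\big]\Big|\le C_kN^{-\alpha}.$$

(c) *Vanishing noise.* If $\rho$ is replaced by the solution of (2) with $\nu=0$, then (a) holds with right side $C\nu$.

For signed charges, (2) reads
$$\partial_t\rho^\pm\pm m_\pm\nabla\cdot\big(\rho^\pm K*(\rho^+-\rho^-)\big)=\nu m_\pm\Delta\rho^\pm-(m_++m_-)\rho^+\rho^- .\tag{3}$$
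The recombination coefficient is the sum of the mobilities and does not depend on the noise. This is the law proposed by Langevin in 1903 [9]. Its classical justification is a two-body calculation [4, 9, 14].

### 1.2 Previous results

Van Meurs and Tardy [12] proved Theorem 1 for signed charges in $d=2$ with equal mobilities. Their proof uses a squared Bessel structure that the Coulomb force lacks when $d\ge3$. They left the mean-field limit open.

Van Meurs, Peletier and Slangen [11] studied the planar system *without* removal. For small coupling they proved subsequential convergence to a conservative equation. They also asked for the limit with annihilation, noting that the continuum theory [1] leaves unclear how much mass is annihilated. On the line, van Meurs, Peletier and Požár [10] obtained the limit for deterministic annihilating charges with logarithmic interaction.

The Coulomb mean-field theorems of [3, 5, 15] concern conservative limits. So does the recent work of Nguyen and Serfaty [13] on deterministic systems, whose result for attractive Coulomb forces in $d\ge3$ holds for a short time before any collision. Reaction terms have been derived for Brownian particles with a prescribed reaction radius and no long-range force [7, 16].

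To my knowledge, Theorem 2 is the first mean-field limit for Coulomb particles annihilating at collisions in any dimension $d\ge2$, and the first many-body derivation of Langevin's law. The exponent $\alpha$ is not optimized. Noise smaller than $N^{-\alpha}$, including the deterministic particle system, is not covered.

### 1.3 Consequences in the plane

The system of [12] has unit noise and pair force $\pm\gamma x/|x|^2$. For $\gamma=\tilde\gamma/N$, with any $\tilde\gamma>0$, its limit is
$$\partial_t\rho^\pm\pm\tilde\gamma\,\nabla\cdot\Big(\rho^\pm\,\frac{x}{|x|^2}*(\rho^+-\rho^-)\Big)=\tfrac12\Delta\rho^\pm-4\pi\tilde\gamma\,\rho^+\rho^- .$$
If $1\ll4\pi N\gamma\le N^{1/80}$, then the process $X_{t/(2\pi N\gamma)}$ has limit (3) with $m_\pm=1$ and $\nu=0$.

This inviscid limit does not preserve the relation $\rho^++\rho^-=|\rho^+-\rho^-|$ on which the Chapman–Rubinstein–Schatzman model for signed vortices [1] rests. Indeed, take neutral data. Then $\int|x|^2(\rho^++\rho^-)$ is nonincreasing, and (5) below gives $\rho^\pm\le1/t$. Hence the total mass is $O(t^{-1/2})$. Since mass is lost only where $\rho^+\rho^->0$, the two species must overlap at some time, even if they start apart.

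### 1.4 Method

The drift in (1) is divergence free away from collisions. This yields Theorem 1 and essentially uniform bounds on the joint densities of living particles. For the latter we use a dual form of the $L^p$ hierarchy of Bresch, Jabin and Soler [2]. We stop the system when it departs from (2), so that only a short-range force couples the levels of the hierarchy. Jiang and Wu [8] use a related near/far decomposition to reach long times for repulsive kinetic systems.

To count collisions, we replace the survival indicator of a particle by a product of two-body escape probabilities. These are truncated versions of Onsager's reciprocal Boltzmann factor [14]. Two-body correctors also appear in [7, 16]. An $L^1$ stability estimate, uniform in $\nu$, then shows that the system is unlikely to be stopped.

## 2. Proof of Theorem 1

Suppose $n$ particles are alive, and let $\Omega\subset\mathbb R^{dn}$ be the set of configurations of distinct points. The drift $V$ is smooth on $\Omega$. So there is a unique strong solution up to the time $\tau$ at which it has left every compact subset of $\Omega$. Fix $T<\infty$.

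**Step 1: the path is bounded on $[0,\tau\wedge T)$.** We use a function modelled on Graf's construction in scattering theory [6]. Put $Y^i=X^i-\sqrt{2\nu m_i}W^i$, $z_i=1/m_i$ and $z(S)=\sum_{i\in S}z_i$. For a unit vector $e$ and $L>0$, let
$$\Phi(t)=\max_{S\subset\{1,\dots,n\}}\Big\{\sum_{i\in S}z_i\,e\cdot Y_t^i+L\,z(S)^2\Big\}.$$
Let $S$ be a maximizer, $i\in S$ and $j\notin S$. Comparison with $S\setminus\{i\}$ and $S\cup\{j\}$ gives
$$e\cdot(Y^i-Y^j)\ge L(z_i+z_j).$$
Choose $L$, depending on the Brownian paths on $[0,T]$, so that this forces $|X^i-X^j|\ge1$. Forces internal to $S$ cancel in $\sum_{i\in S}z_i\dot Y^i$, and the remaining forces are bounded. Thus $\Phi'\le C$ almost everywhere. Since $\Phi\ge z_i\,e\cdot Y^i$, the claim follows.

**Step 2: occupation times.** For each $f\in L^1_{\rm loc}(\mathbb R^{dn})$ and each starting point in $\Omega$,
$$\int_0^{\tau\wedge T}|f(X_t)|\,dt<\infty\quad\text{a.s.}\tag{4}$$
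Indeed, $\nabla\cdot V=0$ in $\Omega$, so constants solve the forward equation. Apply the maximum principle on smooth bounded domains exhausting $\Omega$. It shows that a bound on the initial density persists for the law of $X_t$ on $\{t<\tau\}$. With Step 1, this proves (4) for almost every starting point.

For an arbitrary starting point, the law of $X_s$ on $\{s<\tau\}$ is absolutely continuous for $s>0$, by ellipticity. Apply the Markov property at time $s$ and let $s\downarrow0$.

**Step 3: only one pair meets.** Since $K\in L^1_{\rm loc}$, (4) shows that the pair forces are integrable in time. Hence $X_{\tau-}$ exists on $\{\tau\le T\}$, and it lies outside $\Omega$.

For two different pairs $\{i,j\}$ and $\{k,l\}$, possibly overlapping, put $\varrho^2=|x_i-x_j|^2+|x_k-x_l|^2$. Then $\varrho$ is comparable to the distance to a subspace of codimension $2d$. The drift and the quadratic variation density of $\log\varrho(X_t)$ are bounded by
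$$C(\varrho^{-2}+|V|\varrho^{-1})\le C\big(\varrho^{-2}+|V|^{(d+1)/d}+\varrho^{-d-1}\big).$$
This function is locally integrable, because $d+1<2d$ and $(d-1)(d+1)/d<d$. By (4), $\log\varrho(X_t)$ has a finite limit at $\tau$. So exactly one pair coincides in $X_{\tau-}$.

**Step 4: this pair is attractive.** Let $J_{ij}>0$ and $Z=X^i-X^j$. On the event that $\{i,j\}$ is the coinciding pair, all other forces are bounded on $[0,\tau)$. The drift of $\log|Z|$ is then at least $c|Z|^{-d}-C|Z|^{-1}$, with $c>0$ and a finite random $C$. This is bounded below, so the local martingale part of $\log|Z|$ would have to tend to $-\infty$. A continuous local martingale is a time-changed Brownian motion, so this has probability zero.

Remove the pair and restart, using the strong Markov property. There are at most $N/2$ restarts. ∎

## 3. The limit equation

**Lemma 3.** For $\nu\in[0,1]$, (2) has a unique global nonnegative solution that is smooth and decays exponentially with its derivatives. On $[0,T]$ the following hold, with constants independent of $\nu$.

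(i) For all $n\ge0$, $|\nabla^n\rho^a|\le C_ne^{-|x|}$ and $|\nabla^nv^a|\le C_n$.

(ii) The solutions with viscosities $\nu$ and $0$ differ by at most $C\nu$ in $L^1$.

(iii) Let $\mathcal L^a=v^a\cdot\nabla+\nu m_a\Delta-\Lambda^a$ and $0<\varepsilon\le1$. Let $\phi$ be the bounded solution of $(\partial_s+\mathcal L^a)\phi=0$ on $[0,t]$, with smooth terminal data satisfying $|\nabla^j\phi_t|\le\varepsilon^{-j}$ for $j=0,1,2$. Then
$$|\nabla^j\phi_s|\le C\ell_s^{-j}\quad(j=0,1,2),\qquad \ell_s:=\big(\varepsilon^2+\nu(t-s)\big)^{1/2}.$$

*Proof.* Local existence in the norms $Y_n=\max_a\|e^{\langle x\rangle}\nabla^n\rho^a\|_\infty$, where $\langle x\rangle=(1+|x|^2)^{1/2}$, follows from the usual iteration with $v$ and $\Lambda$ frozen. We give the a priori bounds. Write (2) as
$$(\partial_t+v^a\cdot\nabla-\nu m_a\Delta)\rho^a=-\rho^a\sum_b(c_{ab}+\kappa_{ab})\rho^b.\tag{5}$$
Each $c_{ab}+\kappa_{ab}$ equals $m_a|J_{ab}|$ or $m_b|J_{ab}|$, so it is positive. Hence $\|\rho^a\|_\infty$ does not increase. Neither does $\|\rho^a\|_1$. Therefore $v$ is bounded, and $\|\nabla v\|_\infty\le C\log(e+Y_1)$ by the standard logarithmic potential estimate. Also $\|\nabla^nv\|_\infty\le CY_n$.

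Differentiate (5) and apply the maximum principle with weight $e^{\langle x\rangle}$. This gives successively
$$Y_0'\le CY_0,\qquad Y_1'\le CY_1\log(e+Y_1),\qquad Y_n'\le C_n(1+Y_n)\quad(n\ge2),$$
where $C_n$ depends on the bounds of lower order. Global existence and (i) follow.

By (i), for every $f\in L^1$,
$$\|\nabla\cdot(\rho^aK*f)\|_1\le\big(\|\rho^a\|_\infty+\||K|*|\nabla\rho^a|\|_\infty\big)\|f\|_1\le C\|f\|_1.\tag{6}$$
Transport in divergence form and diffusion are $L^1$ contractions. So two solutions with viscosities $\nu,\nu'$ satisfy
$$\frac d{dt}\|\rho-\rho'\|_1\le C\|\rho-\rho'\|_1+C|\nu-\nu'|.$$
This gives uniqueness and (ii).

For (iii), let $P=-\partial_s-v^a\cdot\nabla-\nu m_a\Delta$. For $j=0,1,2$,
$$P|\nabla^j\phi|^2\le-2\nu m_a|\nabla^{j+1}\phi|^2+C\sum_{n\le j}|\nabla^n\phi|^2 .$$
Since $-\partial_s\ell_s^2=\nu$, the function $Q=\phi^2+m_a\ell_s^2|\nabla\phi|^2+m_a^2\ell_s^4|\nabla^2\phi|^2$ satisfies $PQ\le CQ$. The maximum principle bounds $Q$. ∎

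Theorem 2(c) follows from Theorem 2(a) and (ii).

## 4. Correlation bounds

### 4.1 Notation

We may assume that $N$ is large. Constants $C,c$ are independent of $N$ and $\nu$. The notation $A\lesssim B$ means $A\le C(\log N)^CB$. Set
$$r=N^{-\alpha},\qquad\varepsilon=N^{-1/(d+2)},\qquad\delta=\varepsilon/\nu,\qquad p=R=\log N,\qquad q=\frac p{p-1}.$$
Then
$$\varepsilon\le r\le\nu,\qquad N\varepsilon^d=\varepsilon^{-2},\qquad r^2p/\nu\le N^{-\alpha}\log N\to0 .$$

Let $\theta$ be a smooth radial probability density supported in $B_{1/2}$, and let $\chi=\theta*\theta$. Write $\theta_\ell,\chi_\ell$ for their mass-preserving rescalings to length $\ell$. Put
$$K_\ell=K-K*\chi_\ell,\qquad g_\ell=g-g*\chi_\ell,\qquad\omega_\ell(x)=|x|^{1-d}1_{|x|\le\ell}.$$
Away from the origin, $\nabla g_\ell=-K_\ell$ and $\Delta g_\ell=\chi_\ell$. Newton's theorem gives
$$|K_\ell|\le C\omega_\ell,\qquad0\le g_\ell\le C\ell\,\omega_\ell,\qquad|\nabla^jK*\chi_\ell|\le C(|x|+\ell)^{1-d-j}\quad(j=0,1).\tag{7}$$
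Also $\chi_\ell\le C\omega_\ell/\ell$. For $1/N\le\ell\le1$, our choice of $p$ gives $\|\omega_\ell\|_q\le C\ell^{1-d/p}\le C\ell$.

Let $\mu=\sum_a\mu^a$ and define the stopping time
$$\sigma=T\wedge\inf\Big\{t:\sum_a\|\mu_t^a-\rho_t^a\|_*>r^{d+1}\Big\}.$$
Testing against translates of $\chi_r$ and $K*\chi_r$, we find a constant $M$ such that, for $t<\sigma$,
$$\|\chi_r*\mu_t\|_\infty\le M,\qquad\|K*\chi_r*\mu^a_t-K*\rho^a_t\|_\infty\le Cr.\tag{8}$$

### 4.2 The main a priori estimate

For a set $I$ of labels, put $X^I=(X^i)_{i\in I}$ and $\sigma_I=\sigma\wedge\min_{i\in I}\zeta_i$.

**Proposition 4.** There is a constant $C_*$ such that, for all nonempty $I$, all $t\le T$ and all Borel $\psi\ge0$,
$$\mathbb E[\psi(X^I_t);\,t<\sigma_I]\le C_*^{|I|}\|\psi\|_q .$$

*Proof.* Let $k=|I|$. Constants in this proof do not depend on $k$. Let $\Omega_I$ be the open set of distinct $k$-tuples such that $N^{-1}\sum_{j\in I}\chi_r(x_i-x_j)<M+1$ for all $i\in I$. Define
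$$b^i(s,x)=v^{a_i}(s,x_i)+\frac1N\sum_{j\in I\setminus\{i\}}c_{ij}K_r(x_i-x_j).$$
The field $b=(b^i)_{i\in I}$ is smooth on $\Omega_I$, and $|\nabla\cdot b|\le Ck$ there. By (8), before time $\sigma_I$ we have $X^I\in\Omega_I$ and
$$|V^i-b^i(s,X^I)|\le C_1r+\frac CN\sum_{j\notin I,\ j\text{ alive}}\omega_r(X^i-X^j).\tag{9}$$

*The dual problem.* Take a smooth bounded open set $O\Subset\Omega_I$ and $0\le\psi\in C_c^\infty(O)$. Solve
$$\partial_s\phi+b\cdot\nabla\phi+\nu\sum_{i\in I}m_i\Delta_i\phi+C_1r\sum_{i\in I}|\nabla_i\phi|=0,\qquad\phi|_{\partial O}=0,\qquad\phi_t=\psi .$$
The nonlinearity is globally Lipschitz in the gradient. A fixed point argument and Schauder estimates therefore give a solution in $C^{1,2}([0,t]\times\bar O)$. It is nonnegative by the maximum principle. Extend it by zero outside $O$.

Multiply the equation by $\phi^{q-1}$ and integrate. This is justified by using $(\phi+\lambda)^{q-1}-\lambda^{q-1}$ and letting $\lambda\downarrow0$. Since $q-1\ge1/p$, Young's inequality gives
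$$\frac1q\frac d{ds}\|\phi\|_q^q\ge\frac{c\nu}p\sum_i\int\phi^{q-2}|\nabla_i\phi|^2-Ck\Big(1+\frac{r^2p}\nu\Big)\|\phi\|_q^q .$$
As $q\le2$, Hölder's inequality gives $\|\nabla_i\phi\|_q^2\le\|\phi\|_q^{2-q}\int\phi^{q-2}|\nabla_i\phi|^2$. Hence, for a constant $C_2$,
$$\|\phi_0\|_q^2+\frac{c\nu}p\int_0^te^{2C_2ks}\sum_i\|\nabla_i\phi_s\|_q^2\,ds\le e^{2C_2kt}\|\psi\|_q^2.\tag{10}$$

*The hierarchy.* Let $\tau_O$ be the exit time of $X^I$ from $O$. Apply Itô's formula to $\phi(s,X^I_s)$ up to $t\wedge\sigma_I\wedge\tau_O$. The nonlinear term absorbs the term $C_1r$ in (9). Since $\phi\ge0$, we obtain
$$\begin{aligned}\mathbb E[\psi(X_t^I);\,t<\sigma_I\wedge\tau_O]\le{}&\mathbb E\,\phi_0(X_0^I)\\&+\frac CN\sum_{i\in I,\,j\notin I}\int_0^t\mathbb E\big[|\nabla_i\phi_s(X^I_s)|\,\omega_r(X^i_s-X^j_s);\,s<\sigma_{I\cup\{j\}}\big]\,ds.\end{aligned}\tag{11}$$

Let $C_0\ge1$ bound the initial one-particle densities, and put $y_k(t)=2(1-\frac t{2T})^{-k}$. We prove by downward induction on $k$ that
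$$\mathbb E[\psi(X_t^I);\,t<\sigma_I]\le y_k(t)^{1/2}\,C_0^k\,e^{C_2kt}\,\|\psi\|_q.\tag{12}$$
For $k=N$ the sum in (11) is empty. For $k<N$, apply (12) at level $k+1$ to the function $|\nabla_i\phi_s(x_I)|\,\omega_r(x_i-x_j)$, whose $L^q$ norm is at most $Cr\|\nabla_i\phi_s\|_q$. By Cauchy–Schwarz and (10), the right side of (11) is at most
$$C_0^ke^{C_2kt}\|\psi\|_q\Big[1+Cr\Big(\frac{kp}\nu\int_0^ty_{k+1}\Big)^{1/2}\Big].$$
Because $r^2p/\nu\to0$, for large $N$ the square of the bracket is at most
$$2+\frac k{2T}\int_0^ty_{k+1}=y_k(t).$$
Letting $O\uparrow\Omega_I$ proves (12) for $0\le\psi\in C_c^\infty(\Omega_I)$. The law of $X^I_t$ on $\{t<\sigma_I\}$ is carried by $\Omega_I$. By duality it has an $L^p$ density, and (12) holds for all Borel $\psi\ge0$. Finally, $y_k\le2^{k+1}$. ∎

### 4.3 Consequences

Let $\eta_i$ be the first time that $|X^i|\ge R$, and let $\xi_i=\sigma\wedge\zeta_i\wedge\eta_i$. A function of the relative position of two particles is understood to vanish once either has been removed.

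**Tree bound.** Take a tree on at most four distinct labels, one of which is $i$. Give each edge $\{j,l\}$ a length $\ell_{jl}\in\{\varepsilon,1\}$. Apply Proposition 4 to $1_{B_R}(x_i)\prod\omega_{\ell_{jl}}(x_j-x_l)$, whose $L^q$ norm factorizes. This gives
$$\mathbb E\Big[\prod_{\text{edges}}\omega_{\ell_{jl}}(X_t^j-X_t^l);\ t<\xi_i\Big]\lesssim\prod_{\text{edges}}\ell_{jl}.\tag{13}$$
At $t=0$ this also holds without the restriction $t<\xi_i$, by independence.

**Density bound.** Let $n=\lceil2e^2C_*N\varepsilon^d\rceil$. Let $G_t$ be the event that each cube of the grid $\varepsilon\mathbb Z^d$ meeting $B_{R+3}$ contains fewer than $n$ living particles at time $t$. Since $\varepsilon^{d/q}\le e\,\varepsilon^d$,
$$\mathbb P(G_t^c,\ t<\sigma)\le CR^d\varepsilon^{-d}\binom Nn\big(C_*\varepsilon^{d/q}\big)^n\le CR^d\varepsilon^{-d}2^{-n}\le N^{-10}.\tag{14}$$

**Error fields.** Define
$$w^a=\theta_\varepsilon*(\mu^a-\rho^a),\qquad\tilde v^a=\sum_bc_{ab}K*(\chi_\varepsilon*\mu^b-\rho^b),\qquad\tilde\Lambda^a=\sum_b\kappa_{ab}(\chi_\varepsilon*\mu^b-\rho^b),$$
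and $\|w\|_1=\sum_a\|w^a\|_1$. Then
$$V^i=(v^{a_i}+\tilde v^{a_i})(X^i)+U^i,\qquad U^i=\frac1N\sum_{j\ne i}c_{ij}K_\varepsilon(X^i-X^j).\tag{15}$$
By (13), $\mathbb E[|U^i_t|;\,t<\xi_i]\lesssim\varepsilon$.

**Lemma 5.** At all times,
$$|\tilde v^a|+|\tilde\Lambda^a|\le C\varepsilon^{-d},\qquad\|\nabla\cdot(\rho^a\tilde v^a)\|_1\le C(\|w\|_1+\varepsilon).$$
On $G_t\cap\{t<\sigma\}$ we also have
$$|\tilde v^a|\le Cr,\qquad|\nabla\tilde v^a|\le C\log N,\qquad|\tilde\Lambda^a|\le C\qquad\text{in }B_{R+1},$$
$$\int_{B_R}(|\tilde v^a|+|\tilde\Lambda^a|)\,d\mu\le C(\|w\|_1+\varepsilon).$$

*Proof.* The first bound follows from (7). Write
$$\chi_\varepsilon*\mu^b-\rho^b=\theta_\varepsilon*w^b+(\chi_\varepsilon*\rho^b-\rho^b).$$
The last term is $O(\varepsilon)$ in $L^1\cap L^\infty$. With (6), this gives the second bound.

On $G_t$, each grid cube meeting $B_{R+3}$ has $\mu$-mass at most $C\varepsilon^d$. Summing over cubes and using (7) bounds $\nabla\tilde v^a$ and $\tilde\Lambda^a$. The kernel $K*\chi_\varepsilon-K*\chi_r$ is supported in $B_r$ and bounded by $C(|x|+\varepsilon)^{1-d}$. Its convolution with $\mu^b$ is therefore $O(r)$ in $B_{R+1}$, and (8) gives $|\tilde v^a|\le Cr$ there.

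The same summation gives $\sup_y\int_{B_R}(\theta_\varepsilon+|K*\theta_\varepsilon|)(x-y)\,\mu(dx)\le C$. The last bound follows from the decomposition above and Fubini's theorem. ∎

**Exit bound.** We have
$$\mathbb P(\eta_i\le\sigma)\lesssim\varepsilon.\tag{16}$$
Indeed, by (14), (15) and Lemma 5, $\int_0^{\xi_i}|V^i|\,dt$ is at most a constant plus a nonnegative variable of mean $\lesssim\varepsilon$. Moreover, $\sup_{t\le T}|W^i_t|\ge cR$ has probability at most $Ce^{-c'R^2}$.

## 5. The collision rate

Put $\beta=1/(N\nu)$ and $\beta_{ij}=\beta\max(-J_{ij},0)$. Define
$$u_{ij}=1-\exp\big(-\beta_{ij}\,g_\varepsilon(X^i-X^j)\big),\qquad\Theta^i_t=1_{t<\zeta_i}\prod_{j\ne i}(1-u_{ij}).$$
Then $0\le\Theta^i\le1$. By Theorem 1, a particle is removed only by meeting an attractive partner. So $\Theta^i$ tends to zero *continuously* at $\zeta_i$.

The next proposition shows that $\Theta^i$ is close to the survival indicator and decays at Langevin's rate.

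**Proposition 6.** On $[0,\xi_i]$,
$$d\Theta^i=-\Theta^i\,(\Lambda^{a_i}+\tilde\Lambda^{a_i})(X^i)\,dt+dA^i+\sum_lH^{il}\cdot dW^l,\tag{17}$$
where $A^i$ has finite variation. With $H^{il}_t=0$ for $t\ge\xi_i$, we have for every $t\le T$
$$\mathbb E\int_0^{\xi_i}|dA^i|+\mathbb E[1-\Theta_0^i]+\mathbb E[1-\Theta^i_t;\,t<\xi_i]+\sum_l\mathbb E|H^{il}_t|\lesssim\delta.\tag{18}$$
Moreover,
$$\mathbb E\int_0^T\sum_l|H^{il}|^2dt\le C,\qquad\mathbb E\int_0^T\sum_l\Big(\sum_i|H^{il}|\Big)^2dt\lesssim N.\tag{19}$$

*Proof.* Write $\omega_{ij}=\omega_\varepsilon(X^i-X^j)$ and $\omega'_{ij}=\omega_1(X^i-X^j)$. By (7),
$$u_{ij}\le\min(1,C\beta\varepsilon\,\omega_{ij}).\tag{20}$$
Since $1-\Theta^i\le\sum_ju_{ij}$ before $\zeta_i$, the two middle terms in (18) are bounded by (13).

**Step 1: the two-body cancellation.** Let $\{i,j\}$ be attractive and put $D=\nu(m_i+m_j)$. Then $D\beta_{ij}=\kappa_{ij}/N$. Since $|K*\chi_\varepsilon|\le CN$, we can write
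$$V^i-V^j=-D\beta_{ij}K_\varepsilon(X^i-X^j)+S_{ij},\qquad|S_{ij}|\le C+\frac CN\sum_{n\ne i,j}(\omega'_{in}+\omega'_{jn}).$$
Away from the origin, the function $u=1-e^{-\beta_{ij}g_\varepsilon}$ satisfies
$$\nabla u=-(1-u)\beta_{ij}K_\varepsilon,\qquad\Delta u=(1-u)\big(\beta_{ij}\chi_\varepsilon-\beta_{ij}^2|K_\varepsilon|^2\big).$$
In Itô's formula the two terms containing $|K_\varepsilon|^2$ cancel exactly. The drift of $u_{ij}$ is therefore
$$(1-u_{ij})\Big[\frac{\kappa_{ij}}N\chi_\varepsilon(X^i-X^j)-\beta_{ij}K_\varepsilon(X^i-X^j)\cdot S_{ij}\Big].\tag{21}$$
For two pairs sharing one label, $|d\langle u_{ij},u_{il}\rangle|\le C\nu\beta^2\omega_{ij}\omega_{il}\,dt$.

**Step 2: the continuous error.** For now, also stop when particle $i$ comes within a small distance $\lambda>0$ of another living particle. The product rule and (21) give (17), with
$$|H^{il}|\le C\sqrt\nu\,\beta\,\omega_{il}\quad(l\ne i),\qquad|H^{ii}|\le C\sqrt\nu\,\beta\sum_{j\ne i}\omega_{ij}.\tag{22}$$
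By (13), $\sum_l\mathbb E|H_t^{il}|\lesssim\varepsilon/\sqrt\nu\le\delta$.

The continuous part of $A^i$ has a density bounded by
$$\frac C{N\varepsilon^d}+C\beta\sum_{j:\,\beta_{ij}>0}\omega_{ij}|S_{ij}|+C\nu\beta^2\sum_{j\ne l}\omega_{ij}\omega_{il},$$
where $j,l\ne i$. The first term compensates for the contribution of particle $i$ itself to $\chi_\varepsilon*\mu$. By (13), the expectation on $\{t<\xi_i\}$ is $\lesssim\varepsilon^2+\varepsilon/\nu+\varepsilon^2/\nu\lesssim\delta$.

**Step 3: the jumps.** The process $\Theta^i$ jumps only when two other particles $j,l$ annihilate. The jump lies between $0$ and the left limit of $u_{ij}+u_{il}$. At that moment $u_{jl}$ tends to $1$. Hence the sum of the jumps on $[0,\xi_i]$ is at most
$$\sum_{j,l}(u_{ij}u_{jl})\big((\xi_i\wedge\zeta_j\wedge\zeta_l)-\big),\tag{23}$$
where the sum is over ordered pairs with $i,j,l$ distinct.

By (20), (21) and $\nu\beta=1/N$, the absolute value of the drift of $u_{ij}u_{jl}$ is at most a constant times
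$$\begin{aligned}&\frac\beta N\,\omega_{ij}\omega_{jl}+\beta^2\varepsilon\,\omega_{ij}\omega_{jl}\Big(1+\frac1N\sum_{n\ne i,j,l}(\omega'_{in}+\omega'_{jn}+\omega'_{ln})\Big)\\&\qquad+\frac\beta N\Big(\omega_{jl}(\omega'_{ij}+\omega'_{il})+\omega_{ij}(\omega'_{il}+\omega'_{jl})\Big).\end{aligned}$$
The first term comes from the $\chi_\varepsilon$ terms and the covariation. The last line comes from the summands $n=i$ in $S_{jl}$ and $n=l$ in $S_{ij}$, where we used $u\le1$.

Every product here is a tree. By (13), the expectation before the stopping time in (23) is
$$\lesssim\beta\varepsilon^2/N+\beta^2\varepsilon^3+\beta\varepsilon/N\lesssim\delta/N^2.$$
The initial value of $u_{ij}u_{jl}$ has mean $\lesssim\beta^2\varepsilon^4\le\delta/N^2$. Itô's formula, localized away from coincidences, and Fatou's lemma show that each term of (23) has mean $\lesssim\delta/N^2$. This completes the proof of (18), uniformly in $\lambda$.

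**Step 4: the martingale.** Apply Itô's formula to $(\Theta^i)^2\in[0,1]$, whose jumps are nonnegative. By Lemma 5, (14) and (18),
$$\mathbb E\int\sum_l|H^{il}|^2dt\le1+2\,\mathbb E\int_0^{\xi_i}(\Lambda^{a_i}+\tilde\Lambda^{a_i})(X^i)\,dt+2\,\mathbb E\int_0^{\xi_i}|dA^i|\le C.$$
This bound is uniform in $\lambda$, and $\Theta^i$ is continuous at $\zeta_i$. Letting $\lambda\downarrow0$ gives (17) on all of $[0,\xi_i]$.

Finally,
$$\sum_l\Big(\sum_i|H^{il}|\Big)^2\le2\sum_{i,l}|H^{il}|^2+2\sum_{i,j,l\text{ distinct}}|H^{il}||H^{jl}|.$$
By (22) and (13), the last sum has mean $\lesssim N^3\nu\beta^2\varepsilon^2\le N$. ∎

## 6. Proof of Theorem 2(a)

For $t\le\sigma$ set
$$\hat\mu^a_t=\frac1N\sum_{a_i=a}1_{t<\eta_i}\,\Theta^i_t\,\delta_{X^i_t},\qquad\hat\mu=\sum_a\hat\mu^a.$$
Then $0\le\hat\mu^a\le\mu^a$, and $\hat\mu^a$ is supported in $B_R$. By (16) and (18),
$$\mathbb E\|\mu_0-\hat\mu_0\|_{TV}+\mathbb E\big[\|\mu_t-\hat\mu_t\|_{TV};\,t<\sigma\big]\lesssim\delta.\tag{24}$$

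Let $\phi$ be a smooth deterministic test function. Apply Itô's formula to $\Theta^i\phi(s,X^i)$, using (15) and (17), and subtract the weak form of (2). For $t\le\sigma$ we obtain
$$\begin{aligned}\langle\hat\mu^a_t-\rho^a_t,\phi_t\rangle={}&\langle\hat\mu^a_0-\rho^a_0,\phi_0\rangle+\int_0^t\langle\hat\mu^a_s-\rho^a_s,(\partial_s+\mathcal L^a)\phi\rangle\,ds\\&+\int_0^t\langle\hat\mu^a_s,\tilde v^a\cdot\nabla\phi-\tilde\Lambda^a\phi\rangle\,ds+\mathcal R_t(\phi)+\mathcal M_t(\phi).\end{aligned}\tag{25}$$
Here, with $\phi$ evaluated along $X^i$,
$$\mathcal R_t(\phi)=\frac1N\sum_{a_i=a}\Big[\int_0^{t\wedge\xi_i}\Big(\phi\,dA^i+\big(\Theta^iU^i+\sqrt{2\nu m_i}\,H^{ii}\big)\cdot\nabla\phi\,ds\Big)-1_{\eta_i\le t}\,(\Theta^i\phi)(\eta_i)\Big],$$
$$\mathcal M_t(\phi)=\frac1N\sum_{a_i=a}\int_0^{t\wedge\xi_i}\Big(\phi\sum_lH^{il}\cdot dW^l+\sqrt{2\nu m_i}\,\Theta^i\,\nabla\phi\cdot dW^i\Big).$$

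### 6.1 Stability before the stopping time

**Proposition 7.** For all $t\le T$, $\ \mathcal E(t):=\mathbb E[\|w_t\|_1;\,t<\sigma]\lesssim\delta$.

*Proof.* Fix $t$ and $a$. For $x\in\mathbb R^d$, let $\phi^x$ solve $(\partial_s+\mathcal L^a)\phi^x=0$ with $\phi^x_t=\theta_\varepsilon(x-\cdot)$. For $j=0,1,2$ and all $y$,
$$\int|\nabla^j\phi_s^x(y)|\,dx\le C\ell_s^{-j},\qquad\int|\nabla^j\phi_s^x(y)|^2dx\le C\varepsilon^{-d}\ell_s^{-2j},\tag{26}$$
where derivatives act on $y$. The first bound follows by duality from Lemma 3(iii), applied to terminal data $\theta_\varepsilon*f$ with $|f|\le1$. The second follows from the first and the pointwise bound $C\varepsilon^{-d}\ell_s^{-j}$ given by the same lemma. Note that
$$\int_0^t\ell_s^{-1}ds\le C\nu^{-1/2},\qquad\int_0^t\ell_s^{-2}ds\lesssim\nu^{-1},\qquad r\ell_s^{-1}\le(t-s)^{-1/2}.$$

Insert $\phi^x$ in (25). The second term on the right vanishes. We estimate the others in the seminorm
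$$[F]=\mathbb E\Big[\int_{B_{R+1}}|F(x)|\,dx;\ t<\sigma\Big].$$
The left side of (25) is $\theta_\varepsilon*(\hat\mu^a_t-\rho^a_t)(x)$. Its seminorm controls $\mathbb E[\|w_t^a\|_1;\,t<\sigma]$ up to an error $\lesssim\delta$, by (24) and $\int_{B_R^c}\rho^a\lesssim1/N$.

*The initial term.* By (24) we may replace $\hat\mu_0$ by $\mu_0$. The mean of $\langle\mu_0^a-\rho_0^a,\phi_0^x\rangle$ has $L^1(dx)$ norm at most $CN^{-1/2}$. By independence and (26), its variance has integral at most $C/(N\varepsilon^d)=C\varepsilon^2$. This term therefore has seminorm $\lesssim\delta$.

*The martingale.* By Itô's isometry, Minkowski's inequality in $L^2(dx)$, (19) and (26),
$$\int\mathbb E|\mathcal M_t(\phi^x)|^2dx\le\frac C{N^2\varepsilon^d}\,\mathbb E\int_0^t\Big[\sum_l\Big(\sum_i|H^{il}|\Big)^2+N\nu\ell_s^{-2}\Big]ds\lesssim\varepsilon^2.$$
Hence $[\mathcal M_t]\lesssim\varepsilon$.

*The remainder.* By (16), (18), (26) and the bound on $U^i$,
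$$[\mathcal R_t]\lesssim\delta+(\varepsilon+\sqrt\nu\,\delta)\int_0^t\ell_s^{-1}ds\lesssim\delta.$$

*The error fields.* At a time $s<t$, the event $G_s^c$ contributes a negligible amount, by (14) and the first bound of Lemma 5. We therefore work on $G_s\cap\{s<\sigma\}$. There, Lemma 5 and (26) give
$$\int|\langle\hat\mu_s^a,\tilde\Lambda^a\phi_s^x\rangle|\,dx\le C(\|w_s\|_1+\varepsilon).$$
To bound $\int|\langle\hat\mu^a_s,\tilde v^a\cdot\nabla\phi^x_s\rangle|\,dx$, split
$$\hat\mu^a=(\hat\mu^a-\theta_\varepsilon*\hat\mu^a)+(\theta_\varepsilon*\hat\mu^a-\rho^a)+\rho^a,$$
and use Lemma 5 and (26) on each part.

- The first part moves mass by at most $\varepsilon$ inside $B_{R+1}$. It contributes at most $C\varepsilon(\ell_s^{-1}\log N+r\ell_s^{-2})$, whose time integral is $\lesssim\delta$.
- Inside $B_{R+1}$, the second part contributes at most $Cr\ell_s^{-1}(\|w_s\|_1+\|\mu_s-\hat\mu_s\|_{TV}+\varepsilon)$. Outside $B_{R+1}$ it equals $-\rho^a$ and contributes $\lesssim\varepsilon^{-d}N^{-1}\ell_s^{-1}\le\varepsilon$.
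- For the third part, integrate by parts. It contributes at most $C\|\nabla\cdot(\rho^a\tilde v^a)\|_1\le C(\|w_s\|_1+\varepsilon)$.

Summing over $a$ gives
$$\mathcal E(t)\le C(\log N)^C\delta+C\int_0^t(t-s)^{-1/2}\,\mathcal E(s)\,ds.$$
The constant in front of the integral contains no logarithm and is independent of $\nu$. Since $\mathcal E\le2$, the singular Gronwall inequality concludes the proof. ∎

Together with Lemma 5 and (14), this gives for each $a$
$$\mathbb E\int_0^\sigma\!\!\int_{B_R}(|\tilde v^a|+|\tilde\Lambda^a|)\,d\mu_s\,ds\lesssim\delta.\tag{27}$$

### 6.2 Removing the stopping time

Let $h=\delta^{1/4}\in[\varepsilon,1]$. Use (25) with the time-independent functions $\phi^x=\theta_h(x-\cdot)$, and measure each term by $\mathbb E\int_{B_{R+1}}\sup_{t\le\sigma}|\cdot|\,dx$.

These test functions satisfy (26) with $h$ in place of $\ell_s$, also for $j=3$. The initial term, $\mathcal R$ and $\mathcal M$ are $\lesssim\delta/h$, by the estimates above and Doob's inequality. So is the term containing the error fields, by (27). For the term containing $\mathcal L^a\phi^x$, write
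$$\hat\mu^a-\rho^a=(\hat\mu^a-\mu^a)+w^a+\big[(\mu^a-\rho^a)-\theta_\varepsilon*(\mu^a-\rho^a)\big].$$
By (24) and Proposition 7, this term is $\lesssim\delta h^{-2}+\varepsilon h^{-3}\lesssim h$. Since $\|f\|_*\le\|\theta_h*f\|_1+h\|f\|_{TV}$, we obtain
$$\mathbb E\sup_{t\le\sigma}\sum_a\|\hat\mu^a_t-\rho^a_t\|_*\lesssim h.\tag{28}$$

We next replace $\hat\mu$ by $\mu$, uniformly in time. Let $n(t)$, $\hat n(t)$ and $\bar n(t)$ be the total masses of $\mu_t$, $\hat\mu_t$ and $\sum_a\rho^a_t$. The function $n$ is nonincreasing, $\bar n$ is Lipschitz, and $|n-\bar n|\le\|w\|_1$. For $h\le t\le\sigma$, averaging over $[t-h,t]$ gives
$$n(t)-\bar n(t)\le Ch+\frac1h\int_0^\sigma\|w_s\|_1\,ds .$$
This also holds for $t<h$, because $n(0)=\bar n(0)=1$. Now
$$\|\mu_t-\hat\mu_t\|_{TV}=(n-\bar n)(t)+(\bar n-\hat n)(t).$$
So (28) and Proposition 7 yield
$$\mathbb E\sup_{t\le\sigma}\sum_a\|\mu^a_t-\rho^a_t\|_*\lesssim\delta^{1/4}.$$

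If the distance exceeds $r^{d+1}$ somewhere on $[0,T]$, then by right continuity it is at least $r^{d+1}$ at time $\sigma$. Since $\delta\le N^{-(5d+9)\alpha}$, Markov's inequality gives
$$\mathbb P\Big(\sup_{t\le T}\sum_a\|\mu_t^a-\rho_t^a\|_*>r^{d+1}\Big)\lesssim\delta^{1/4}r^{-d-1}\le N^{-\alpha(d+5)/4}.\tag{29}$$
As $(d+5)/4>1$, this probability is at most $CN^{-\alpha}$, and so is $\mathbb P(\sigma<T)$. The distance is always at most $2$, so (a) follows. ∎

## 7. Proof of Theorem 2(b)

By enlarging $T$ we may assume $t_i<T$. Particles of the same species are exchangeable, and $N_a\ge cN$. Thus (27) and (19) give, for all $i\ne j$,
$$\mathbb E\int_0^{\xi_i}(|\tilde v^{a_i}|+|\tilde\Lambda^{a_i}|)(X^i)\,dt\lesssim\delta,\qquad\mathbb E\int_0^T|H^{ij}|^2dt\le\frac CN.\tag{30}$$
Since $v$ is Lipschitz, (15) and Gronwall's inequality imply
$$\mathbb E\sup_{t\le\xi_i}|X^i_t-\bar X^i_t|\lesssim\delta.\tag{31}$$

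For $i\le k$ put
$$P^i_t=\exp\int_0^t\Lambda^{a_i}(s,\bar X^i_s)\,ds,\qquad Z^i_t=(\Theta^iP^i)_{t\wedge t_i\wedge\xi_i}.$$
These processes are bounded. By (17), (18), (30) and (31), $Z^i-Z^i_0$ is the sum of the martingale $\int_0^{t\wedge t_i}P^i\sum_lH^{il}\cdot dW^l$ and a process of expected total variation $\lesssim\delta$.

Let
$$\Gamma=F\big((\bar X^i_{\cdot\wedge t_i})_{i\le k}\big)\prod_{i\le k}(P^i_{t_i})^{-1}.$$
Then $\mathbb E\Gamma$ is the second expectation in (b). Given the initial positions, $\Gamma$ is a bounded function of $W^1,\dots,W^k$ that is Lipschitz for the uniform norm. Let $\mathcal F_t$ be generated by the initial positions and the noise up to time $t$. By the Clark–Ocone formula, $\Gamma_t=\mathbb E[\Gamma\mid\mathcal F_t]$ satisfies
$$d\Gamma_t=\sum_{l\le k}\gamma^l_t\cdot dW^l_t,\qquad|\gamma^l|\le C_k.$$

Apply the product rule to $\Gamma_t\prod_{i\le k}Z^i_t$. The finite variation parts, including jumps, contribute $\lesssim\delta$ in expectation. So do the covariations $\langle\Gamma,Z^i\rangle$, by (18).

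For $i\ne j$, the continuous covariation of $Z^i$ and $Z^j$ has density at most $C\sum_l|H^{il}||H^{jl}|$. The terms with $l\notin\{i,j\}$ contribute $\lesssim N\nu\beta^2\varepsilon^2\le1/N$, by (22) and (13). The terms with $l\in\{i,j\}$ contribute at most $CN^{-1/2}$, by (19), (30) and Cauchy–Schwarz. Using also $\mathbb E[1-\Theta_0^i]\lesssim\delta$, we conclude that
$$\Big|\mathbb E\Big[\Gamma\prod_{i\le k}Z^i_T\Big]-\mathbb E\Gamma\Big|\lesssim\delta .$$

By (16) and (29), outside an event of probability at most $C_kN^{-\alpha}$ we have $\sigma=T$ and $\eta_i>T$ for all $i\le k$. In that case
$$\Gamma\prod_{i\le k}Z_T^i=F\big((\bar X^i_{\cdot\wedge t_i})_{i\le k}\big)\prod_{i\le k}\Theta^i_{t_i}.$$
Replace each $\Theta^i_{t_i}$ by $1_{\zeta_i>t_i}$ using (18), and then replace $\bar X^i$ by $X^i$ using (31). Each replacement changes the expectation by $\lesssim\delta$. This proves (b). ∎

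## References

1. L. Ambrosio, E. Mainini, S. Serfaty, *Gradient flow of the Chapman–Rubinstein–Schatzman model for signed vortices*, Ann. Inst. H. Poincaré C 28 (2011).
2. D. Bresch, P.-E. Jabin, J. Soler, *A new approach to the mean-field limit of Vlasov–Fokker–Planck equations*, Anal. PDE 18 (2025).
3. D. Bresch, P.-E. Jabin, Z. Wang, *Mean field limit and quantitative estimates with singular attractive kernels*, Duke Math. J. 172 (2023).
4. P. Debye, *Reaction rates in ionic solutions*, Trans. Electrochem. Soc. 82 (1942).
5. N. Fournier, B. Jourdain, *Stochastic particle approximation of the Keller–Segel equation and two-dimensional generalization of Bessel processes*, Ann. Appl. Probab. 27 (2017).
6. G. M. Graf, *Asymptotic completeness for N-body short-range quantum systems: a new proof*, Comm. Math. Phys. 132 (1990).
7. A. Hammond, F. Rezakhanlou, *The kinetic limit of a system of coagulating Brownian particles*, Arch. Ration. Mech. Anal. 185 (2007).
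8. N. Jiang, J. Wu, *Quantitative propagation of chaos on arbitrary finite time intervals for the three-dimensional repulsive Vlasov–Poisson–Fokker–Planck equation*, arXiv:2610.40422.
9. P. Langevin, *Recombinaison et mobilités des ions dans les gaz*, Ann. Chim. Phys. 28 (1903).
10. P. van Meurs, M. A. Peletier, N. Požár, *Discrete-to-continuum convergence of charged particles in 1D with annihilation*, Arch. Ration. Mech. Anal. 246 (2022).
11. P. van Meurs, M. A. Peletier, T. Slangen, *Global existence and mean-field limit for a stochastic interacting particle system of signed Coulomb charges*, Potential Anal. 63 (2025).
12. P. van Meurs, Y. Tardy, *Strong well-posedness of a singular SDE for signed Coulomb particles*, arXiv:2605.16788.
13. Q. H. Nguyen, S. Serfaty, *Singular mean-field limits via a multiscale mollification metric*, arXiv:2607.10686.
14. L. Onsager, *Initial recombination of ions*, Phys. Rev. 54 (1938).
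15. S. Serfaty, *Mean field limit for Coulomb-type flows*, with an appendix by M. Duerinckx and S. Serfaty, Duke Math. J. 169 (2020).
16. A.-S. Sznitman, *Propagation of chaos for a system of annihilating Brownian spheres*, Comm. Pure Appl. Math. 40 (1987).
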